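\documentclass[a4paper,oneside]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\Hyp}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\e}{\varepsilon}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Pol}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fq}{\mathfrak{q}}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
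\newtheorem{definition}[theorem]{Definition}

\title{Length spectra of negatively curved manifolds\\ and of linear representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the marked length spectrum of a closed negatively curved manifold is a continuous homogeneous function of the Jordan projection of a linear representation if and only if the manifold is locally symmetric. The two dimensions are arbitrary, and the representation is not assumed to be discrete or Anosov. In particular, a reductive action on a symmetric space which has the length spectrum of such a manifold preserves a totally geodesic copy of its universal cover. This answers, in all dimensions and ranks, a question asked by Glorieux for quasi-Fuchsian groups.
\end{abstract}

\section{Introduction}

This paper is about two ways of giving a length to the elements of a fundamental group. One uses the closed geodesics of a Riemannian metric, and the other uses the eigenvalues of a linear representation. We show that they agree only in the classical examples.

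Throughout, $(\Sigma,g)$ is a closed connected $C^\infty$ Riemannian manifold of dimension $n\geq 2$ with negative sectional curvature, $X$ is its universal cover and $\G=\pi_1(\Sigma)$. The translation length of an isometry $h$ of a metric space $Y$ is
$$\ell_Y(h):=\inf_{y\in Y}\dist(y,hy),$$
and the \emph{marked length spectrum} of $g$ is the function $\ell_g(\g):=\ell_X(\g)$ on $\G$. The \emph{Jordan projection} of a matrix $h\in\GL_N(\R)$ is the vector
$$\lambda(h):=(\lambda_1(h),\dots,\lambda_N(h))$$
of the logarithms of the moduli of its eigenvalues, in non-increasing order. Translation lengths in hyperbolic spaces, Hilbert lengths $\frac12(\lambda_1-\lambda_N)$ and root lengths $\lambda_i-\lambda_{i+1}$ are all homogeneous functions of $\lambda$.

The comparison between these two kinds of lengths arises as the equality case of entropy inequalities. For a quasi-Fuchsian group and an invariant disk in $\Hyp^3$ with negatively curved induced metric, O.~Glorieux \cite{Glo} proved that the entropy of the disk is at most the critical exponent times the geodesic intersection, with equality exactly when the intrinsic and ambient length spectra are proportional. He asked whether a quasi-Fuchsian group whose length spectrum is proportional to that of a negatively curved surface has to be Fuchsian, and he settled the case of constant curvature. E.~Fricker and A.~Furman \cite{FF} then gave a positive answer for all negatively curved surfaces.

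The question makes sense for any manifold and any representation. Our main result answers it in this generality.

\begin{theorem}\label{th-linear}
The following are equivalent.
\begin{enumerate}
\item There are a homomorphism $\rho:\G\to\GL_N(\R)$ and a continuous function $\Phi:\R^N\to\R$, positively homogeneous of degree one, such that $\ell_g(\g)=\Phi(\lambda(\rho(\g)))$ for all $\g\in\G$.
\item The metric $g$ is locally symmetric.
\end{enumerate}
\end{theorem}

We can also identify the representation. Let $G$ be a non-trivial connected semisimple Lie group with trivial center and no compact factor. Let $\fa$ be a Cartan subspace and $\lambda:G\to\fa^+$ the Jordan projection to a closed Weyl chamber. An element is \emph{loxodromic} if its Jordan projection is in the interior of $\fa^+$.

\begin{theorem}\label{th-dense}
Let $\rho:\G\to G$ have Zariski dense image and let $\varphi\in\fa^*$. Suppose that
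\begin{equation}\label{eq-hyp}
\ell_g(\g)=\varphi(\lambda(\rho(\g)))\qquad\text{whenever $\rho(\g)$ is loxodromic.}
\end{equation}
Then $G=G_1\times G'$, where $G_1$ has real rank one and $\varphi$ depends only on the first factor, and there is an equivariant homothety from $X$ onto the symmetric space of $G_1$.
\end{theorem}

No positivity is required of $\varphi$. Y.~Benoist \cite{Ben97} proved that the Jordan projections of a Zariski dense subgroup span $\fa$. By Theorem \ref{th-dense}, a metric which is not locally symmetric always adds an independent direction: the vectors $(\ell_g(\g),\lambda(\rho(\g)))$ span $\R\times\fa$. As another example, a closed strictly convex projective manifold which is not hyperbolic has Zariski dense holonomy \cite{Ben00}, so its Hilbert length spectrum is not the length spectrum of any negatively curved Riemannian metric.

For isometric actions we obtain the following.

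\begin{corollary}\label{cor-sym}
Let $Y$ be a symmetric space of non-compact type and let $\rho:\G\to\Isom(Y)$ satisfy $\ell_Y(\rho(\g))=\ell_g(\g)$ for all $\g\in\G$. Suppose that the Zariski closure of $\rho(\G)$ is reductive, which is automatic if $Y$ has rank one. Then there is a $\rho$-equivariant, totally geodesic, isometric embedding of $X$ in $Y$.
\end{corollary}

Glorieux suggested that equidistant surfaces in Fuchsian manifolds should be the only equality cases in his inequality. This is the case $n=2$ of the next statement, a case which can also be deduced from \cite{FF} and \cite{Ota90}.

\begin{corollary}\label{cor-equi}
Suppose that $\G$ acts on $\Hyp^{n+1}$ by isometries and that $X$ is a properly embedded $\G$-invariant hypersurface with its induced metric. Then $\ell_g$ and $\ell_{\Hyp^{n+1}}$ are proportional if and only if $\G$ preserves a totally geodesic hyperplane and $X$ is at constant distance from it.
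\end{corollary}

In Corollary \ref{cor-sym}, the symmetry of $Y$ cannot be replaced by negative curvature.

\begin{proposition}\label{prop-ex}
The fundamental group of every closed orientable hyperbolic surface has a convex cocompact action on a Hadamard $4$-manifold of pinched negative curvature, which has the length spectrum of the surface and preserves no totally geodesic plane.
\end{proposition}

Besides \cite{FF}, the closest earlier results assume that $\G$ is already known to be a lattice, or that both lengths are algebraic. If $\rho$ is the holonomy of a closed rank one locally symmetric manifold, Theorem \ref{th-dense} is due to J.-P.~Otal and C.~Croke for surfaces \cite{Ota90,Cro}, and to U.~Hamenst\"adt in higher dimensions \cite{Ham}, using the theorem of Besson, Courtois and Gallot \cite{BCG}. We use these results in the last step of the proof. Our contribution is to show that no other representation can occur. M.~Bourdon \cite{Bou} treated locally symmetric $\Sigma$ and $\mathrm{CAT}(-1)$ targets. Two representations were compared by I.~Kim \cite{Kim} and by F.~Dal'Bo and I.~Kim \cite{DK}.

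The proof starts from two known facts. The length spectrum determines a cross ratio at infinity, and this cross ratio is a symplectic area in the space of geodesics \cite{Ota92,Ham}. The same function has been used to prove the regularity of conjugacies, for surfaces \cite{FO} and under bunching assumptions \cite{GRH}. On the algebraic side, the cross ratio is analytic on a product of flag manifolds, and its mixed Hessian has a rank $r$. We prove that $r=n-1$.

The difficulty is that the Riemannian cross ratio is in general not differentiable, and the limit set could be a fractal. However, each horosphere is smooth, and the cross ratio is a smooth function of a pair of horospheres. At small scales we invert this relation, and express a horosphere as a smooth function of the corresponding flag, up to an error of arbitrarily high order. Zariski density then allows us to differentiate an identity which was known only on the limit set.

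Section \ref{sec-riem} describes the Riemannian cross ratio. Theorem \ref{th-dense} is proved in Section \ref{sec-dense}, and the other statements in Section \ref{sec-general}.

\section{Riemannian cross ratio}\label{sec-riem}

We put $d:=n-1$, so that $\partial X$ is a $d$-sphere. In this section we fix $\g_0\in\G\setminus\{1\}$, with attracting and repelling fixed points $\g_0^+$ and $\g_0^-$.

\subsection{Lengths and cross ratio}

Let $(\xi|\eta)$ be the Gromov product at some base point. For $\xi_i,\eta_j\in\partial X$ with $\xi_i\neq\eta_j$, set
$$[\xi_1,\xi_2;\eta_1,\eta_2]:=2(\xi_1|\eta_2)+2(\xi_2|\eta_1)-2(\xi_1|\eta_1)-2(\xi_2|\eta_2).$$
This is the limit of $\sum_{i,j}(-1)^{i+j}\dist(a_i,b_j)$ as $a_i\to\xi_i$ and $b_j\to\eta_j$. It is continuous and $\G$-invariant. It tends to $+\infty$ when $\xi_1$ and $\eta_2$ come together while the three other pairs stay apart. It determines the lengths, since
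\begin{equation}\label{eq-period}
[\g^-,\g^+;\g\eta,\eta]=2\ell_g(\g)\qquad(\eta\neq\g^\pm).
\end{equation}
We need the following form of the converse, which goes back to \cite{Ota92}.

\begin{lemma}\label{lem-T}
If $\g\g_0^+\neq\g_0^-$, the limit $T(\g):=\lim_{k\to\infty}\big(\ell_g(\g_0^k\g)-k\ell_g(\g_0)\big)$ exists. If $\tau_i,\g_j\in\G$ satisfy $\tau_i\g_0^-\neq\g_j\g_0^+$ for $i,j\in\{1,2\}$, then
$$[\tau_1\g_0^-,\tau_2\g_0^-;\g_1\g_0^+,\g_2\g_0^+]=\sum_{i,j}(-1)^{i+j}\,T(\tau_i^{-1}\g_j).$$
\end{lemma}

\begin{proof}
Take $o$ on the axis of $\g_0$ and write $k=k'+k''$ with $k'=\lfloor k/2\rfloor$. The element $h_k=\g_0^{k'}\g\g_0^{k''}$ is conjugate to $\g_0^k\g$, and $h_k^{\pm1}o\to\g_0^\pm$. Hence its axis converges to the axis of $\g_0$, and
$$\ell_g(\g_0^k\g)=\dist(o,h_ko)+o(1)=\dist(\g_0^{-k'}o,\g\g_0^{k''}o)+o(1).$$
After subtracting $k\ell_g(\g_0)$, this converges to the signed distance between two horospheres centered at $\g_0^-$ and $\g\g_0^+$. For $\g=\tau_i^{-1}\g_j$, the distance above is $\dist(\tau_i\g_0^{-k'}o,\g_j\g_0^{k''}o)$, and the formula follows.
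\end{proof}

\subsection{Generating functions}

Let $D$ be the closed unit ball of $\R^d$. Let $\cO$ be the convex set of smooth functions $S:D\to\R$ with $S(0)=0$, $|\nabla S|<1$ and $\|\nabla^2S\|<1/2$. For $S,U\in\cO$, the contraction principle gives a unique solution $(p,q)$ of
$$p=\nabla S(q),\qquad q=\nabla U(p),$$
and it lies in the interior of $D\times D$.

\begin{definition}
We set $\Psi(S,U):=S(q)+U(p)-p\cdot q$.
\end{definition}

By the implicit function theorem, $\Psi$ is smooth along smooth families. Since $(p,q)$ is a critical point of the expression defining $\Psi$, we have
\begin{align}
d\Psi(\dot S,\dot U)&=\dot S(q)+\dot U(p),\label{eq-d1}\\
\partial_S\partial_U\Psi(\dot S,\dot U)&=\nabla\dot U(p)\cdot\big(I-\nabla^2S(q)\nabla^2U(p)\big)^{-1}\nabla\dot S(q).\label{eq-d2}
\end{align}
By \eqref{eq-d1}, $\Psi$ is $1$-Lipschitz in each variable for the uniform norm. Note also that $\Psi(0,U)=0$, and that $\Psi(S,U)=S(\sigma)$ when $U$ is the linear form $\langle\sigma,\cdot\rangle$.

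\begin{lemma}\label{lem-gen}
There are homeomorphisms $u\mapsto\eta(u)$ and $s\mapsto\xi(s)$ from a neighborhood of $0$ in $\R^d$ onto neighborhoods of $\g_0^+=\eta(0)$ and $\g_0^-=\xi(0)$, with the following properties. In these charts, $\g_0$ and $\g_0^{-1}$ respectively act as smooth local diffeomorphisms whose differentials at $0$ have spectral radius less than $1$. For small $\e>0$ and $|u|,|s|\leq\e/2$, there are $S^\e_u,U^\e_s\in\cO$ such that
\begin{equation}\label{eq-gen}
\Delta(u,s):=[\g_0^-,\xi(s);\g_0^+,\eta(u)]=\e^2\,\Psi(S_u^\e,U_s^\e).
\end{equation}
Moreover:
\begin{enumerate}
\item[(i)] $\nabla S^\e_u(0)=u/\e$;
\item[(ii)] $S^\e_{\e\sigma}\to\langle\sigma,\cdot\rangle$ in $C^\infty(D)$ as $\e\to0$, uniformly for $|\sigma|\leq1/2$;
\item[(iii)] for every $K$, the function $S^\e_u$ differs on $D$ from its Taylor polynomial of degree $K$ at $0$ by $O(\e^{K-1})$, uniformly in $u$.
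\end{enumerate}
The same statements hold for $U_s^\e$.
\end{lemma}

\begin{proof}
The space of oriented geodesics of $X$ is a smooth manifold of dimension $2d$, homeomorphic to the set of pairs $(\xi,\eta)$ of distinct points of $\partial X$. The geodesic flow makes $T^1X$ a principal $\R$-bundle over it. The Liouville form is a connection on this bundle, and its curvature $\omega$ is symplectic.

The sets $\{\xi=\text{const}\}$ and $\{\eta=\text{const}\}$ are the projections of the strong unstable and strong stable manifolds, which are horizontal. So they form two transverse families of smooth Lagrangian submanifolds. By the stable manifold theorem \cite{HPS}, they vary continuously in the local $C^\infty$ topology. A horizontal lift of a path in one of them stays normal to a fixed horosphere. Therefore the holonomy around a quadrilateral with vertices $(\xi_i,\eta_j)$ and sides in these submanifolds is the cross ratio, up to a sign fixed by the conventions (see \cite{Ota92,Ham}).

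Choose Darboux coordinates $(p,q)$ centered at $(\g_0^-,\g_0^+)$ in which the two transverse Lagrangians $\{\xi=\g_0^-\}$ and $\{\eta=\g_0^+\}$ are $\{q=0\}$ and $\{p=0\}$. Let $(\g_0^-,\eta(u))$ and $(\xi(s),\g_0^+)$ be the points with coordinates $(u,0)$ and $(0,s)$. The statement on $\g_0^{\pm1}$ is the hyperbolicity of the closed geodesic.

For small $u$ and $s$, the Lagrangians $\{\eta=\eta(u)\}$ and $\{\xi=\xi(s)\}$ contain graphs $\{p=\nabla S_u(q)\}$ and $\{q=\nabla U_s(p)\}$ over a fixed ball, with
$$S_u(0)=U_s(0)=0,\qquad\nabla S_u(0)=u,\qquad\nabla U_s(0)=s.$$
The functions $S_u$ and $U_s$ depend continuously on $u$ and $s$ in the $C^\infty$ topology, and $S_0=U_0=0$. Let $(p,q)$ be the intersection of the two graphs. The integrals of $q\cdot dp$ along the sides of the quadrilateral
$$(0,0)\to(0,s)\to(p,q)\to(u,0)\to(0,0)$$
are $0$, $U_s(p)$, $S_u(q)-p\cdot q$ and $0$. By Stokes' formula, after changing the sign of the coordinate $q$ if necessary,
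$$\Delta(u,s)=S_u(q)+U_s(p)-p\cdot q.$$

Finally put $S_u^\e(q)=\e^{-2}S_u(\e q)$ and $U_s^\e(p)=\e^{-2}U_s(\e p)$. This multiplies the derivatives of order $j$ by $\e^{j-2}$, and all the assertions follow.
\end{proof}

\section{Zariski dense case}\label{sec-dense}

In this section we prove Theorem \ref{th-dense}, and its hypotheses are in force. We first construct boundary maps which preserve the cross ratios. We then compare the rank of the algebraic cross ratio with the dimension of $\partial X$, and deduce that the limit set is the whole flag manifold.

\subsection{Algebraic cross ratio}\label{sec-alg}

We refer to \cite[Chapter 6]{BQ} for the following standard facts. Let $\Pi$ be the set of simple restricted roots. For each $\alpha\in\Pi$ there is an irreducible real algebraic representation $V_\alpha$ of $G$ whose highest restricted weight $\chi_\alpha$ is a positive multiple of the fundamental weight of $\alpha$, and whose highest weight space is a line $\R v_\alpha$. The spectral radius of $h\in G$ on $V_\alpha$ is $e^{\chi_\alpha(\lambda(h))}$. The element $h$ is loxodromic if and only if it is proximal on every $V_\alpha$. Let $f_\alpha\in V_\alpha^*$ be equal to $1$ on $v_\alpha$ and to $0$ on the other weight spaces.

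A Zariski dense subgroup contains a loxodromic element. We fix $\g_0\in\G$ with $\rho(\g_0)$ loxodromic, and we conjugate $\rho$ so that $\rho(\g_0)\in M\exp(\fa^+)$, where $M$ is the centralizer of $\fa$ in the maximal compact subgroup.

Write
$$\varphi=\sum_{\alpha\in\theta}c_\alpha\chi_\alpha,\qquad\theta\subset\Pi,\quad c_\alpha\neq0.$$
The set $\theta$ is not empty since $\ell_g(\g_0)>0$. Let $P$ and $P^-$ be the opposite parabolic subgroups which stabilize the lines $\R v_\alpha$, respectively $\R f_\alpha$, for all $\alpha\in\theta$. Put $\F=G/P$ and $\F^-=G/P^-$. The flags $aP^-$ and $bP$ are \emph{transverse} if $f_\alpha(a^{-1}bv_\alpha)\neq0$ for all $\alpha\in\theta$. With $\Pi$ in place of $\theta$ we get the minimal parabolic subgroups $P_0$, $P_0^-$ and the corresponding notion of transversality. Set
$$L(h):=\sum_{\alpha\in\theta}c_\alpha\log|f_\alpha(hv_\alpha)|,\qquad
[a_1P^-,a_2P^-;b_1P,b_2P]_\varphi:=\sum_{i,j}(-1)^{i+j}L(a_i^{-1}b_j).$$
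This cross ratio is well defined, analytic and $G$-invariant on the set where each $a_iP^-$ is transverse to each $b_jP$.

We have $\fg=E\oplus\fl\oplus E'$, where $E$ and $E'$ are the Lie algebras of the unipotent radicals of $P^-$ and $P$, and $\fl$ is that of $P\cap P^-$. We use the charts $z\mapsto e^zP$ for $z\in E$, and $z'\mapsto e^{z'}P^-$ for $z'\in E'$. In these charts $\rho(\g_0)$ and $\rho(\g_0)^{-1}$ respectively act by the linear maps
$$A:=\Ad\rho(\g_0)|_E,\qquad A':=\Ad\rho(\g_0)^{-1}|_{E'},$$
which have spectral radius less than $1$. Put
$$\Omega(z,z'):=[P^-,e^{z'}P^-;P,e^zP]_\varphi=L(e^{-z'}e^z).$$
Then $\Omega(z,0)=\Omega(0,z')=0$.

Let $\mathrm B$ be the Killing form and let $H\in\fa$ be dual to $\varphi$. For $\alpha\in\theta$ the number $\alpha(H)$ has the sign of $c_\alpha$, and the other simple roots vanish on $H$. For $Z\in\fg$ we have $\sum_\alpha c_\alpha f_\alpha(Zv_\alpha)=\mathrm B(H,Z)$. Since $f_\alpha\circ e^z=f_\alpha$ and $e^{z'}v_\alpha=v_\alpha$, this gives
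\begin{equation}\label{eq-dOmega}
\partial_{z'}\Omega(z,0)=-\mathrm B(\Ad(e^z)H,\cdot)|_{E'},\qquad
\partial_z\Omega(0,z')=\mathrm B(\Ad(e^{z'})H,\cdot)|_E .
\end{equation}
Hence the mixed Hessian $\partial_z\partial_{z'}\Omega(0,0)$ is the form $(z,z')\mapsto\mathrm B([H,z],z')$. It is a perfect pairing between $E_1:=[H,E]$ and $E_1':=[H,E']$, which are invariant under $A$ and $A'$. Its rank is
$$r:=\dim E_1=\dim E_1'.$$
The cross ratio is $G$-invariant and the $G$-orbit of $(P^-,P)$ is open. So the mixed Hessian of $\Omega$ has rank $r$ at every point near $(0,0)$.

\subsection{Two uses of Zariski density}

\begin{lemma}\label{lem-zar}
For $\eta\in\partial X$ and a non-empty open set $O\subset\partial X$, the set $\{\rho(\g)\mid\g\eta\in O\}$ is Zariski dense in $G$.
\end{lemma}

\begin{proof}
The action on $\partial X$ is minimal, so finitely many translates of $O$ cover $\partial X$. Hence finitely many left translates of our set cover $\rho(\G)$. We conclude since $G$ is irreducible for the Zariski topology.
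\end{proof}

From now on $k$ is an integer tending to infinity, and
$$\e=\e_k:=e^{-\kappa k}.$$
We fix a small closed ball $B_0\subset\R^d$ centered at $0$. For $u,s\in B_0$ we write $u_k=\g_0^ku$ and $s_k=\g_0^{-k}s$ in the charts of Lemma \ref{lem-gen}. We choose $\kappa>0$ so small that, uniformly on $B_0$,
\begin{equation}\label{eq-kappa}
\|A^k\|,\ \|A'^k\|,\ |u_k|,\ |s_k|=O(\e^3).
\end{equation}

\begin{definition}
Consider a sequence of smooth maps $h_k$ between two fixed finite-dimensional vector spaces, defined on any given ball for $k$ large. We call it \emph{slow} if, on every ball and for every $j\geq0$, its derivatives of order $j$ are $O(\e^j)$.
\end{definition}

By the chain rule, a slow sequence remains slow after composition on the left with maps whose derivatives of each order are bounded independently of $k$.

\begin{lemma}\label{lem-slow}
Let $B$ be a closed ball centered at $0$ in a Euclidean space $V$.
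\begin{enumerate}
\item[(a)] If $h_k$ is slow and $h_k(\zeta)=O(\e^m)$ for each $\zeta$ in a Zariski dense subset of $V$, then $\|h_k\|_{C^j(B)}=O(\e^m)$ for every $j$.
\item[(b)] If $h_k$ and $h_k'$ are real valued and slow, and their uniform norms on $B$ are at least $c\e^m$ with $c>0$, then $\sup_B|h_kh_k'|\geq c'\e^{2m}$ for some $c'>0$ and all large $k$.
\item[(c)] If $w:V\to\R^d$ is a polynomial map of degree at most $K$, then $\Leb(w(B))\leq C_1\sup_B\|\Lambda^dDw\|$, where $C_1$ depends only on $B$, $d$ and $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
On every ball, a slow sequence differs from its Taylor polynomials of degree $l$ at $0$ by $O(\e^{l+1})$ in the $C^l$ norm. Taking $l\geq\max(j,2m)$, we reduce (a) and (b) to polynomials of degree at most $l$. A Zariski dense set contains a finite set on which evaluation of these polynomials is injective, so (a) follows from the equivalence of norms. By compactness, the product of two such polynomials of norm $1$ has norm bounded from below, which gives (b).

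Part (c) is a simple case of Yomdin's quantitative Sard theorem \cite{YC}. By semialgebraic choice, applied with the coefficients of $w$ as parameters, $w|_B$ has a section over $w(B)$ whose image $Z\subset B$ is semialgebraic, of dimension at most $d$ and of bounded complexity. The Cauchy--Crofton formula bounds the $d$-dimensional measure of $Z$. The area formula for $w|_Z$ gives the result.
\end{proof}

\subsection{Boundary maps}

We will use the following remark twice. Let $p_i$ be non-zero regular functions on a vector space or on $G$. Suppose that $\sum t_i\log|p_i|$ is constant on a non-empty open set, for some real numbers $t_i$. Then the rational form $\sum t_i\,dp_i/p_i$ vanishes on the complexification. Taking residues, we get an equality of divisors
\begin{equation}\label{eq-div}
\sum_i t_i\dv(p_i)=0.
\end{equation}
On a vector space, unique factorization then shows that $\sum t_i\log|p_i|$ takes the same constant value wherever all the $p_i$ are non-zero.

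\begin{proposition}\label{prop-bdry}
There are continuous, injective, $\rho$-equivariant maps $x:\partial X\to\F$ and $y:\partial X\to\F^-$, with $x(\g_0^+)=P$ and $y(\g_0^-)=P^-$, such that
\begin{equation}\label{eq-cr}
[\xi_1,\xi_2;\eta_1,\eta_2]=[y(\xi_1),y(\xi_2);x(\eta_1),x(\eta_2)]_\varphi
\end{equation}
whenever both sides are defined.
\end{proposition}

\begin{proof}
We omit $\rho$ when $\G$ acts on flags. On $V_\alpha$, the operator $\rho(\g_0)^k$ divided by its top eigenvalue converges to $v_\alpha\otimes f_\alpha$. Suppose that $\g P_0$ is transverse to $P_0^-$. Then $\rho(\g_0^k\g)$ is loxodromic for large $k$, and
$$\varphi(\lambda(\rho(\g_0^k\g)))-k\varphi(\lambda(\rho(\g_0)))\longrightarrow L(\rho(\g)).$$
By \eqref{eq-hyp} and Lemma \ref{lem-T},
\begin{equation}\label{eq-orbit}
[\tau_1\g_0^-,\tau_2\g_0^-;\g_1\g_0^+,\g_2\g_0^+]=[\tau_1P^-,\tau_2P^-;\g_1P,\g_2P]_\varphi,
\end{equation}
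provided that $\tau_i\g_0^-\neq\g_j\g_0^+$ and $\tau_iP_0^-$ is transverse to $\g_jP_0$ for all $i,j$.

Let $\mathcal L\subset\partial X\times G/P_0$ be the closure of the $\G$-orbit of $(\g_0^+,P_0)$. It projects onto $\partial X$. Let $(\eta,b_1P_0)$ and $(\eta,b_2P_0)$ be in $\mathcal L$. We claim that $b_1P=b_2P$.

Call $\tau\in\G$ good if $\tau\g_0^-\neq\eta$ and $\tau P_0^-$ is transverse to $b_1P_0$ and to $b_2P_0$. Good elements exist by Lemma \ref{lem-zar}. After translating our two points by an element of $\G$, we may assume that $1$ is good. Passing to the limit in \eqref{eq-orbit}, we get
$$[P^-,\tau P^-;b_1P,b_2P]_\varphi=[\g_0^-,\tau\g_0^-;\eta,\eta]=0$$
for all good $\tau$. If $\tau\g_0^-\neq\g_0^+$ and $\tau P_0^-$ is transverse to $P_0$, then $\g_0^{-k}\tau$ is good for large $k$. These elements $\tau$ have Zariski dense image. So the function
$$h(z')=[P^-,e^{z'}P^-;b_1P,b_2P]_\varphi,$$
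which is analytic near $0$, satisfies $h(A'^k\zeta')=0$ for each $\zeta'$ in a Zariski dense subset of $E'$ and all large $k$. The sequence $h\circ A'^k$ is slow. Lemma \ref{lem-slow}(a) gives $D^jh(0)=O(\|A'^{-k}\|^j\e^m)$ for all $j$ and $m$. Taking $m$ large, we see that $h$ vanishes near $0$.

Put $p_{\alpha,i}(a)=f_\alpha(ab_iv_\alpha)$ for $a\in G$. By \eqref{eq-div},
$$\sum_{\alpha\in\theta}c_\alpha\big(\dv p_{\alpha,1}-\dv p_{\alpha,2}\big)=0$$
on the connected complex group $G_{\mathbb C}$. Each component of $\dv p_{\alpha,i}$ is invariant under left multiplication by the stabilizer of $\mathbb Cf_\alpha$, which is parabolic and hence connected. The stabilizers attached to two distinct roots generate $G_{\mathbb C}$. So distinct roots contribute no common component, and $\dv p_{\alpha,1}=\dv p_{\alpha,2}$ for each $\alpha\in\theta$. A nowhere vanishing regular function on a connected semisimple group is constant. Thus $p_{\alpha,1}$ and $p_{\alpha,2}$ are proportional, and by irreducibility so are $b_1v_\alpha$ and $b_2v_\alpha$. This proves the claim.

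The image of $\mathcal L$ in $\partial X\times\F$ is therefore a compact graph, and it defines the continuous equivariant map $x$. The map $y$ is obtained in the same way. By Lemma \ref{lem-zar}, the quadruples for which \eqref{eq-orbit} holds are dense in $(\partial X)^4$, so \eqref{eq-cr} follows by continuity.

Suppose finally that $x(\eta_1)=x(\eta_2)$ with $\eta_1\neq\eta_2$. The points $\xi$ for which $y(\xi)$ is transverse to this flag are dense, again by Lemma \ref{lem-zar}. Then $[\xi_1,\xi_2;\eta_1,\eta_2]=0$ on a dense set of pairs $(\xi_1,\xi_2)$, which is impossible as $\xi_1\to\eta_2$. So $x$ is injective, and likewise $y$.
\end{proof}

For $u$ and $s$ near $0$, define $z(u)\in E$ and $z'(s)\in E'$ by $x(\eta(u))=e^{z(u)}P$ and $y(\xi(s))=e^{z'(s)}P^-$. These maps are continuous and vanish at $0$. After shrinking $B_0$, we have
\begin{equation}\label{eq-local}
\Delta(u,s)=\Omega(z(u),z'(s)),\qquad z(u_k)=A^kz(u),\qquad z'(s_k)=A'^kz'(s)
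\end{equation}
on $B_0$. By Lemma \ref{lem-zar}, the sets $z(B_0)$ and $z'(B_0)$ are Zariski dense in $E$ and $E'$.

\subsection{Rank comparison}

The next proposition is the main step. Put
$$\pi(z):=\partial_{z'}\Omega(z,0)|_{E_1'}\in(E_1')^*,\qquad\pi'(z'):=\partial_z\Omega(0,z')|_{E_1}\in E_1^*.$$

\begin{proposition}\label{prop-rank}
We have $r=d$. Moreover, the maps $u\mapsto\pi(z(u))$ and $s\mapsto\pi'(z'(s))$ send every neighborhood of $0$ onto a neighborhood of $0$.
\end{proposition}

\begin{proof}
Choose an integer $C\geq1$ such that, for large $k$, we have $\|A^{-k}\|\,\|A'^{-k}\|\leq\e^{-C}$, and the sets $\{u_k\mid u\in B_0\}$ and $\{s_k\mid s\in B_0\}$ contain the ball of radius $\e^C$ centered at $0$. Then fix
$$K:=2dC+3.$$
The constants below may depend on $K$ but not on $k$, and $c$ denotes various positive constants. Let $B\subset E$ and $B'\subset E'$ be closed balls centered at $0$ which contain $z(B_0)$ and $z'(B_0)$.

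\paragraph{Recovering the horospheres from the flags.}
Let $\Pol$ be the space of polynomials on $\R^d$ of degree at most $K$ which vanish at $0$, and let $m=\dim\Pol$. Choose $\sigma_1,\dots,\sigma_m$ of norm at most $1/2$ such that evaluation at these points is an isomorphism $\Pol\to\R^m$. For $S\in\Pol$ near $0$, put
$$\Theta_k(S):=\big(\Psi(S,U^\e_{\e\sigma_j})\big)_{1\leq j\leq m}.$$
Then $\Theta_k(0)=0$. By Lemma \ref{lem-gen}(ii), $\Theta_k$ converges near $0$, in the $C^\infty$ topology, to the evaluation isomorphism. So for large $k$ it is a diffeomorphism on a fixed neighborhood of $0$, its image contains a fixed ball, and the derivatives of each order of its inverse are bounded independently of $k$. For $\zeta\in E$ define
$$Q_k(\zeta):=\Theta_k^{-1}\Big(\big(\e^{-2}\,\Omega(A^k\zeta,z'(\e\sigma_j))\big)_{1\leq j\leq m}\Big)\in\Pol.$$
We have $z'(\e\sigma_j)\to0$ and $\Omega(0,\cdot)=0$. By \eqref{eq-kappa}, on every ball the argument of $\Theta_k^{-1}$ is $O(\e)$, and its derivatives of order $j\geq1$ are $O(\e^{3j-2})$. Hence $Q_k$ is well defined and slow, with $Q_k=O(\e)$ and $Q_k(0)=0$.

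Let $u\in B_0$, and let $\bar S\in\Pol$ be the Taylor polynomial of $S^\e_{u_k}$. Since $u_k/\e\to0$, it tends to $0$ uniformly in $u$. By Lemma \ref{lem-gen}(iii), the Lipschitz property of $\Psi$, \eqref{eq-gen} and \eqref{eq-local},
$$\Theta_k(\bar S)=\big(\e^{-2}\Delta(u_k,\e\sigma_j)\big)_j+O(\e^{K-1})=\Theta_k(Q_k(z(u)))+O(\e^{K-1}).$$
Thus $\bar S=Q_k(z(u))+O(\e^{K-1})$. Let $w_k(\zeta)\in\R^d$ be the gradient at $0$ of the polynomial $Q_k(\zeta)$. We have shown that, uniformly for $u\in B_0$,
\begin{equation}\label{eq-recover}
\|S^\e_{u_k}-Q_k(z(u))\|_{C^0(D)}=O(\e^{K-1}),\qquad w_k(z(u))=u_k/\e+O(\e^{K-1}).
\end{equation}
Exchanging the two sides, we get a slow sequence $Q_k':E'\to\Pol$ with the same properties relative to $U^\e_{s_k}$.

\paragraph{Leaving the limit set.}
The two sequences
$$W_k(\zeta,\zeta'):=\e^{-2}\,\Omega(A^k\zeta,A'^k\zeta'),\qquad\widetilde W_k(\zeta,\zeta'):=\Psi(Q_k(\zeta),Q'_k(\zeta'))$$
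are slow on $E\times E'$. For $u,s\in B_0$, equations \eqref{eq-local}, \eqref{eq-gen} and \eqref{eq-recover} give
$$W_k(z(u),z'(s))=\Psi(S^\e_{u_k},U^\e_{s_k})=\widetilde W_k(z(u),z'(s))+O(\e^{K-1}).$$
The set $z(B_0)\times z'(B_0)$ is Zariski dense. By Lemma \ref{lem-slow}(a),
\begin{equation}\label{eq-key}
\|W_k-\widetilde W_k\|_{C^2}=O(\e^{K-1})\quad\text{on every ball of $E\times E'$.}
\end{equation}

Let $(p,q)$ be the critical point associated with $(Q_k(\zeta),Q_k'(\zeta'))$. By \eqref{eq-d2}, the mixed Hessian of $\widetilde W_k$ at $(\zeta,\zeta')$ is
\begin{equation}\label{eq-factor}
(v,v')\longmapsto J_k'v'\cdot M_kJ_kv,
\end{equation}
where $M_k=I+O(\e^2)$ is a $d\times d$ matrix, and the linear maps $J_k:E\to\R^d$ and $J_k':E'\to\R^d$ are
$$J_kv=\nabla\big(DQ_k(\zeta)v\big)(q),\qquad J_k'v'=\nabla\big(DQ'_k(\zeta')v'\big)(p).$$
As functions of $(\zeta,\zeta')$, both $J_k$ and $J_k'$ are slow. When $\zeta'=0$ we have $q=0$ and $p=w_k(\zeta)$, so $J_k(\zeta,0)=Dw_k(\zeta)$.

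\paragraph{The inequality $r\leq d$.}
By the choice of $C$, the $r$-th singular value of the mixed Hessian of $W_k$ at $(0,0)$ is at least $c\e^C$. By \eqref{eq-key} and \eqref{eq-factor}, this Hessian is within $O(\e^{K-1})$ of a form of rank at most $d$. Since $K-1>C$, we get $r\leq d$.

\paragraph{The inequality $r\geq d$.}
Let $\bar w_k$ be the Taylor polynomial of degree $K$ of $w_k$. By \eqref{eq-recover}, the continuous map
$$p\longmapsto\bar w_k\big(z(\g_0^{-k}(\e p))\big),\qquad|p|\leq\e^C,$$
is within $O(\e^{K-1})$ of the identity. By Brouwer's theorem, $\bar w_k(B)$ contains a ball of radius $\e^C/2$. By Lemma \ref{lem-slow}(c), some $d\times d$ minor of $D\bar w_k$ has absolute value at least $c\e^{dC}$ at a point of $B$. The same is then true of a minor $\mu_k$ of $J_k$ at a point of $B\times\{0\}$. Symmetrically, it is true of a minor $\mu_k'$ of $J_k'$ at a point of $\{0\}\times B'$.

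By Lemma \ref{lem-slow}(b), $|\mu_k\mu_k'|\geq c\e^{2dC}$ at some point of a fixed ball of $E\times E'$. Now $\mu_k\mu_k'\det M_k$ is a $d\times d$ minor of \eqref{eq-factor}. Since $K-1>2dC$, \eqref{eq-key} shows that the mixed Hessian of $W_k$ has rank at least $d$ at this point. For large $k$ its rank is $r$ on the whole ball. Hence $r=d$.

\paragraph{The image of $\pi\circ z$.}
Define $T_k:\R^d\to(E_1')^*$ by $T_k(p)(v')=\big(DQ_k'(0)v'\big)(p)$. This is a polynomial map between spaces of dimension $d$, of degree at most $K$, with bounded coefficients and with $T_k(0)=0$. By \eqref{eq-d1} and \eqref{eq-key},
\begin{equation}\label{eq-pi}
\e^{-2}\,\pi(A^k\zeta)\circ A'^k=T_k(w_k(\zeta))+O(\e^{K-1})\quad\text{in }C^1(B).
\end{equation}
The differential of the left side at $\zeta=0$ has $d$-th singular value at least $c\e^C$, and $Dw_k(0)$ is bounded. Therefore $|DT_k(0)p|\geq c\e^C|p|$ for all $p$. Now take $|p|\leq\e^{C+1}$ and write $\e p=u_k$ with $u\in B_0$. By \eqref{eq-recover} and \eqref{eq-pi},
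$$\e^{-2}\,\pi(z(\e p))\circ A'^k=DT_k(0)p+O(\e^{2C+2}).$$
On the sphere $|p|=\e^{C+1}$ the linear term has norm at least $c\e^{2C+1}$. So the left side has degree $\pm1$ around $0$, and the image of the ball of radius $\e^{C+2}$ under $\pi\circ z$ is a neighborhood of $0$. This holds for all large $k$. The proof for $\pi'\circ z'$ is the same.
\end{proof}

\subsection{The limit set is the flag manifold}

If the $c_\alpha$ have different signs, $r$ can be smaller than $\dim\F$. We now exclude this.

\begin{lemma}\label{lem-sign}
The numbers $c_\alpha$, for $\alpha\in\theta$, all have the same sign.
\end{lemma}

\begin{proof}
Let $\fq$ be the sum of the eigenspaces of $\ad H$ with non-negative eigenvalue. It is a subalgebra, and $\fq=(E\cap\fq)\oplus\fl\oplus(E'\cap\fq)$. The form $\mathrm B(H,\cdot)$ vanishes on $[\fq,\fq]$, so it integrates to a real valued local homomorphism $\chi$ of the corresponding subgroup. Near the identity, each element of this subgroup can be written $e^ze^Ze^{z'}$ with $z$, $Z$, $z'$ in the three summands. On such an element, both $L$ and $\chi$ equal $\mathrm B(H,Z)$. Consequently
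\begin{equation}\label{eq-null}
\Omega(z,z')=0\qquad\text{for }z\in E\cap\fq,\ z'\in E'\cap\fq
\end{equation}
near the origin, since there $\Omega(z,z')=\chi(e^{-z'})+\chi(e^z)$. The functions $f_\alpha(e^{-z'}e^zv_\alpha)$ are polynomials. By the remark following \eqref{eq-div}, the identity \eqref{eq-null} holds wherever $\Omega$ is defined.

Suppose that $c_\alpha>0>c_\beta$. Then the root space $\fg_{-\beta}$ is contained in $E_1\cap\fq$, and $\fg_\alpha$ is contained in $E_1'\cap\fq$. Take a small non-zero $z_0\in\fg_{-\beta}$, so that $\pi(z_0)\neq0$. By Proposition \ref{prop-rank}, there is a small $u\neq0$ with $\pi(z(u))=\pi(z_0)$.

The orbit map $z\mapsto\Ad(e^z)H$ has constant rank $r$ on $E$. By \eqref{eq-dOmega}, $\pi$ factors through it, and $\pi$ has rank $r$ at $0$. So these two maps have the same fibers near $0$. Hence $e^{-z_0}e^{z(u)}$ centralizes $H$, and $z(u)\in E\cap\fq$. In the same way, using $\fg_\alpha$, we find a small $s\neq0$ with $z'(s)\in E'\cap\fq$.

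Let $\eta_k=\g_0^{-k}\eta(u)$. Then $\eta_k\to\g_0^-$, and $x(\eta_k)=\exp(A^{-k}z(u))P$ with $A^{-k}z(u)\in E\cap\fq$. The sequence
$$\prod_{\alpha'\in\theta}f_{\alpha'}\big(e^{-z'(s)}\exp(A^{-k}z(u))v_{\alpha'}\big),\qquad k\in\mathbb Z,$$
is obtained by evaluating a polynomial along an orbit of an invertible linear map. So it satisfies a linear recurrence which can be run in both directions. It tends to $1$ as $k\to-\infty$, hence it is non-zero for infinitely many positive $k$. For these $k$, when they are large, \eqref{eq-cr} and \eqref{eq-null} give
$$[\g_0^-,\xi(s);\g_0^+,\eta_k]=\Omega(A^{-k}z(u),z'(s))=0.$$
But $\xi(s)\neq\g_0^-$, so the left side tends to $+\infty$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-dense}]
By Lemma \ref{lem-sign}, no root occurring in $E$ vanishes on $H$. Hence $E_1=E$, and Proposition \ref{prop-rank} gives $\dim\F=d$. The map $x:\partial X\to\F$ is a continuous injection between closed connected $d$-manifolds, so it is a homeomorphism.

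In particular $\rho(\g_0)$ has exactly two fixed points in $\F$. It fixes the whole orbit of $P$ under the Weyl group. So the Weyl orbit of $\sum_{\alpha\in\theta}\chi_\alpha$ has at most two elements. The sum of the elements of a Weyl orbit is zero, hence this weight spans an invariant line. Thus $\theta$ consists of the simple root of a rank one factor $G_1$ of $G$. The form $\varphi$ depends only on this factor, and $\F$ is the boundary of its symmetric space $Y_1$.

Let $\rho_1$ be the projection of $\rho$ to $G_1$. Through $x$, the group $\G$ acts properly and cocompactly on the space of distinct triples of $\partial Y_1$, and therefore on $Y_1$. Since $\G$ is torsion free, $\Sigma_1=Y_1/\rho_1(\G)$ is a closed locally symmetric $n$-manifold with fundamental group $\G$. Scale its metric so that its length spectrum is $\varphi\circ\lambda\circ\rho$. This is possible because that function is a multiple of the length spectrum and is positive at $\g_0$.

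Now \eqref{eq-orbit} holds for both $\Sigma$ and $\Sigma_1$, with the same right side. So the equivariant homeomorphism $\partial X\to\partial Y_1$ preserves the cross ratio on a dense set, hence everywhere. By \eqref{eq-period}, $\Sigma$ and $\Sigma_1$ have the same marked length spectrum.

A closed negatively curved manifold with the marked length spectrum of a closed negatively curved locally symmetric manifold is isometric to it, by an isometry inducing the given marking. This is \cite{Ota90,Cro} for $n=2$, and \cite{Ham,BCG} for $n\geq3$. The theorem follows.
\end{proof}

\section{General case}\label{sec-general}

\subsection{Linear representations}\label{sec-reduction}

\begin{proof}[Proof of Theorem \ref{th-linear}]
If $g$ is locally symmetric, then $\ell_g$ is a multiple of $\lambda_1$ in the adjoint representation of $\Isom(X)$.

Conversely, assume (1). Replacing $\rho$ by its semisimplification does not change the eigenvalues, so we may assume that the Zariski closure $\widehat G$ of $\rho(\G)$ is reductive. After passing to a finite cover of $\Sigma$, we may assume that $\rho(\G)$ lies in its identity component. Let $G$ be the adjoint group of this component, divided by its compact factors, and let $\bar\rho:\G\to G$ be the induced Zariski dense representation. The Jordan projection of $\rho(\g)$ in $\widehat G$ has the form
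$$\hat\lambda(\g)=\big(\psi(\g),\lambda(\bar\rho(\g))\big)\in\mathfrak z\oplus\fa,$$
where $\mathfrak z$ is the split part of the center and $\psi:\G\to\mathfrak z$ is a homomorphism. The numbers $\lambda_i(\rho(\g))$ are the values of the weights on $\hat\lambda(\g)$. So $\ell_g=\widehat\Phi\circ\hat\lambda$ for a continuous, positively homogeneous function $\widehat\Phi$. The group $G$ is non-trivial, since otherwise $\ell_g$ would vanish on commutators.

Call $\g$ loxodromic if $\bar\rho(\g)$ is. Let $\g_1,\dots,\g_l$ be loxodromic, with indices taken modulo $l$, and let $t_1,\dots,t_l>0$. Lemma \ref{lem-zar} uses only Zariski density. It provides $\tau_i\in\G$ such that $\tau_i\g_{i+1}^+\neq\g_i^-$, and such that $\bar\rho(\tau_i)$ sends the attracting flag of $\bar\rho(\g_{i+1})$ to a flag transverse to the repelling flag of $\bar\rho(\g_i)$. Put
$$b_k=\g_1^{\lfloor kt_1\rfloor}\tau_1\cdots\g_l^{\lfloor kt_l\rfloor}\tau_l.$$
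The associated periodic broken geodesic in $X$ has long sides and bounded Gromov products at its corners. Hence $\ell_g(b_k)=k\sum t_i\ell_g(\g_i)+O(1)$. On each $V_\alpha$, the operator $\bar\rho(b_k)$, divided by the product of the top eigenvalues of the $\bar\rho(\g_i)^{\lfloor kt_i\rfloor}$, converges to a rank one operator with non-zero trace. Hence $\hat\lambda(b_k)=k\sum t_i\hat\lambda(\g_i)+O(1)$. Dividing by $k$, we obtain
\begin{equation}\label{eq-add}
\widehat\Phi\Big(\sum t_i\hat\lambda(\g_i)\Big)=\sum t_i\,\ell_g(\g_i).
\end{equation}

Separating positive and negative coefficients, we see that every linear relation between the $\hat\lambda(\g_i)$ also holds between the $\ell_g(\g_i)$. So there is a linear form $\hat\varphi$ with $\ell_g=\hat\varphi\circ\hat\lambda$ on loxodromic elements. Let $\iota$ be the opposition involution of $\fa$. Averaging the identities for $\g$ and $\g^{-1}$ removes $\psi$, and gives \eqref{eq-hyp} for $\bar\rho$ with $\varphi=\frac12(\hat\varphi|_\fa+\hat\varphi|_\fa\circ\iota)$. By Theorem \ref{th-dense}, $X$ is symmetric.
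\end{proof}

\subsection{Symmetric spaces and embedded hypersurfaces}

\begin{proof}[Proof of Corollary \ref{cor-sym}]
If $Y$ has rank one, a subgroup with non-reductive Zariski closure fixes a point at infinity. Its commutators then have translation length zero, which is excluded.

Let $\widehat G$ be the Zariski closure of $\rho(\G)$. Since it is reductive, it has a totally geodesic orbit in $Y$ \cite{Mos}, and translation lengths can be computed in this orbit. We use the notation of Section \ref{sec-reduction} for a normal subgroup $\G'$ of finite index. The orbit is $\mathfrak z\times Y_1$, where $Y_1$ is a symmetric space of $G$, and $\ell_g=\|\hat\lambda\|$ on $\G'$ for a Euclidean norm.

By \eqref{eq-add} and strict convexity, the vectors $\hat\lambda(\g)$ of the loxodromic elements lie on a single ray. Their projections span $\fa$ by Benoist's theorem \cite{Ben97}, so $G$ has rank one. Comparing $\g$ with $\g^{-1}$, we see that $\psi$ vanishes on loxodromic elements. These generate $\G'$. Indeed, $\g_0^k\g$ is loxodromic for large $k$ when $\bar\rho(\g)$ lies in a certain non-empty Zariski open set, and every element of $\G'$ is a product of two such $\g$. So $\psi=0$, and $\mathfrak z=0$ by Zariski density.

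Theorem \ref{th-dense} now gives a $\G'$-equivariant homothety $X\to Y_1$. It is an isometry since the lengths agree. It is unique, because the centralizer of $\G'$ in $\Isom(X)$ is trivial. Since $\G'$ is normal, it is therefore $\G$-equivariant.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-equi}]
The hypersurface at distance $R$ from a hyperplane carries $\cosh^2R$ times the hyperbolic metric, which gives one implication.

Suppose that $\ell_g=a\,\ell_{\Hyp^{n+1}}$. By Corollary \ref{cor-sym}, $\G$ acts cocompactly on a hyperplane $\Hyp^n$, and $X$ has constant curvature $-1/a^2$. By the Gauss equation, the principal curvatures of $X$ satisfy
$$\kappa_i\kappa_j=1-1/a^2\qquad(i\neq j).$$
Let $R_0$ and $R_1$ be the minimum and the maximum on $X$ of the distance to $\Hyp^n$. We may assume that $R_1>0$. At a maximum point, comparison with the equidistant hypersurface gives $\kappa_i\geq\tanh R_1$ for the normal pointing towards $\Hyp^n$. So $1-1/a^2\geq\tanh^2R_1>0$.

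The second fundamental form is thus definite everywhere, and $X$ bounds a strictly convex $\G$-invariant set. This set contains $\Hyp^n$, the convex hull of the limit set, and strict convexity gives $R_0>0$. At a minimum point the inner normal points towards $\Hyp^n$, and the opposite comparison gives $0<\kappa_i\leq\tanh R_0$. Hence $\tanh^2R_1\leq1-1/a^2\leq\tanh^2R_0$, and $R_0=R_1$.
\end{proof}

\subsection{A remark on variable ambient curvature}

Corollary \ref{cor-sym} uses the fact that a reductive group of isometries of a symmetric space has a totally geodesic orbit. N.~Monod and P.~Py \cite{MP} showed that this fails in the infinite-dimensional hyperbolic space. We imitate their example in dimension four, using a bundle metric of the kind considered by M.~Anderson \cite{And}.

\begin{proof}[Proof of Proposition \ref{prop-ex}]
Let $\mathrm{pr}:Y\to(\Hyp^2,g_0)$ be the plane bundle of trace-free symmetric bilinear forms. The group $\PSL_2(\R)$ acts on $Y$, and all its orbits except the zero section have dimension three. Let $t$ be the norm in the fibers and let $\vartheta$ be the angular form of the natural connection, so that $d\vartheta$ is $\pm2$ times the area form. The metric
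$$g_Y=dt^2+9\cosh^2t\ \mathrm{pr}^*g_0+\sinh^2t\ \vartheta^2$$
is smooth, complete and invariant. Take an orthonormal frame with $e_0=\partial_t$, with $e_1,e_2$ horizontal and with $e_3$ angular. Put
$$\mu=\frac{\sinh t}{9\cosh^2t},\qquad\nu=\frac1{9\cosh^3t}.$$
By the Gauss and Codazzi equations for the levels of $t$, the curvature operator is block diagonal for the pairs $(e_0\wedge e_1,e_2\wedge e_3)$, $(e_0\wedge e_2,e_3\wedge e_1)$ and $(e_0\wedge e_3,e_1\wedge e_2)$. The first two blocks and the third one are respectively
$$-\begin{pmatrix}1&\pm\nu\\ \pm\nu&1-\mu^2\end{pmatrix},\qquad
-\begin{pmatrix}1&\pm2\nu\\ \pm2\nu&\frac1{9\cosh^2t}+\tanh^2t+3\mu^2\end{pmatrix}.$$
We have $\mu\leq1/18$ and $\nu\leq1/9$, and the last diagonal entry is at least $1/9$. So the curvature is negatively pinched.

Let $\beta$ be a compactly supported smooth function on $[0,\infty)$, equal to a small non-zero constant near $0$. At each point $b\in Y$, add to $g_Y$ the tensor $\beta(t)\,\mathrm{pr}^*b$. If $\beta$ is small in the $C^2$ norm, the new metric is invariant, complete and negatively pinched. The second fundamental form of the zero section in the normal direction $b$ is now a non-zero multiple of $b$.

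The tubes $\{t\leq R\}$ are convex for large $R$, so every cocompact lattice $\G$ of $\PSL_2(\R)$ acts convex cocompactly. Every hyperbolic element is conjugate into the diagonal one-parameter subgroup, on which translation length is a positive multiple of the absolute value of the parameter. After scaling the metric we thus have $\ell_Y=\ell_{\Hyp^2}$ on $\G$.

A totally geodesic plane invariant under the surface group $\G$ would be the convex hull of the limit set of $\G$, which is also the limit set of $\PSL_2(\R)$. It would be invariant under $\PSL_2(\R)$, hence equal to the zero section. But the zero section is not totally geodesic.
\end{proof}

\end{document}
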